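# Doubling of caloric measure and the Fatou theorem in arbitrary open sets

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the $L$-caloric measure of a uniformly parabolic operator with measurable coefficients in an arbitrary open subset of space-time. In the divergence case we prove that the doubling property, suitably normalized, does not depend on the operator: it holds for $L$ if and only if it holds for the heat equation. For sets with thick complement we give a necessary and sufficient geometric condition for doubling, the same in the divergence and nondivergence cases. We also prove a Fatou theorem which needs no doubling. Almost every boundary point carries at most $J$ boundary values of a solution, where $J$ depends only on the dimension and the ellipticity constant.

## 1. Introduction

Safonov and Yuan [SY] proved that in a Lipschitz cylinder the $L$-caloric measures of two concentric surface cylinders of radii $r$ and $2r$ are comparable. This doubling property is the usual route to the Fatou theorem [FGS]. Here we ask in which open sets it holds, whether the answer depends on $L$, and what remains of the Fatou theorem when it fails.

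We consider the operators

$$\text{(D)}\quad Lu=\operatorname{div}(a\nabla u)-u_t,\qquad\qquad \text{(ND)}\quad Lu=\sum_{i,j}a_{ij}D_{ij}u-u_t .$$

The matrix $a=a(x,t)$ is measurable on $\mathbb R^{n+1}$, need not be symmetric, and satisfies
$$a\xi\cdot\xi\ge\nu|\xi|^2,\qquad |a\xi|\le\nu^{-1}|\xi| .$$
Let $Q\subsetneq\mathbb R^{n+1}$ be open, and let $\omega^X$ be its $L$-caloric measure, that is, the exit distribution of the $L$-diffusion (see Section 2).

For $X=(x,t)$ and $Y=(y,s)$ put $|X-Y|=\max(|x-y|,|t-s|^{1/2})$. We write $C_r(Y)$ for the open ball in this metric, $d(X)$ for the distance from $X$ to the complement of $Q$, and $\triangle_r=\triangle_r(Y)=\partial Q\cap C_r(Y)$. Fix $r_0\in(0,\infty]$. With $\rho=\sqrt{t-s}$ and $K\ge1$, set
$$\Pi_K(Y)=\{X\in Q:\ 0<t-s\le r_0^2,\ |x-y|\le K\rho\},$$
$$\Gamma_K(Y)=\{X\in\Pi_K(Y):\ d(X)\ge\rho/K\}.$$

We say that $\omega$ has the *doubling property* if there are $\gamma>0$ and constants $N_K$ such that, for all $K\ge1$, all $Y$ in the parabolic boundary $\partial_pQ$, and all $X\in\Gamma_K(Y)$,

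$$\omega^X(\triangle_R)\le N_K(R/r)^\gamma\,\omega^X(\triangle_r)\qquad(0<r<R),\tag{1.1}$$

$$\omega^X(\triangle_\rho)\ge 1/N_K.\tag{1.2}$$

The normalization (1.2) prevents (1.1) from holding merely because both sides vanish. We shall also use the power bound

$$\omega^X(\triangle_r)\ge N_K^{-1}(r/\rho)^\gamma ,\qquad Y\in\partial_pQ,\quad K\ge 1 .$$

We call it **(P)** when it is required for $X\in\Gamma_K(Y)$ and $r\le\rho$, and **(P\*)** when it is required for $X\in\Pi_K(Y)$ and $r\le\min(\rho,d(X))$. Clearly (P\*) implies (P), with other $N_K$.

THEOREM 1.1. *Let $Q$ be an arbitrary open set.*

(a) *In both cases* (D) *and* (ND), *the doubling property is equivalent to* (P). *If* (P\*) *holds, then* (1.1) *also holds for all $X\in\Pi_K(Y)$, provided $R\le\rho/2$.*

(b) *If the doubling property holds for one operator of the form* (D), *for instance the heat operator, then it holds for all of them. The same is true of* (P\*).

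We call $Q$ *thick* if, for some $c_0\in(0,1)$,

$$\omega^X(\triangle_r(Y))\ge c_0\qquad\text{for all }Y\in\partial Q,\ r>0,\ X\in Q\cap C_{c_0r}(Y).\tag{1.3}$$

By Theorem 2.3 below, this holds for every $L$ if the complement of $Q$ fills a fixed fraction of the lower half of each $C_r(Y)$. In case (D) it follows from the time-backward capacity density condition at all boundary points [MP], [HHK].

A pair $(X,X')$ is a *link* if $t-t'=h^2>0$ and $|x-x'|\le h\le d(X)/2$. Let $k(X,Y,r)\in[0,\infty]$ be the least number of consecutive links leading from $X$ to a point of $C_r(Y)$. We call $Q$ *semi-uniform* if there are constants $A$ and $A_K$ such that

$$k(X,Y,r)\le A\log(\rho/r)+A_K\tag{1.4}$$

for all $K\ge1$, $Y\in\partial_pQ$, $X\in\Gamma_K(Y)$ and $r\le\rho$.

THEOREM 1.2. *Let $L$ be of the form* (D) *or* (ND), *and let $Q$ be thick. Then* (1.1) *implies* (1.2), *and $\omega$ has the doubling property if and only if $Q$ is semi-uniform. Moreover,* (P\*) *holds if and only if* (1.4) *holds for all $X\in\Pi_K(Y)$ and $r\le\min(\rho,d(X))$.*

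In the last theorem, a path *ends in* a set if it stays in that set during some time interval immediately before it leaves $Q$.

THEOREM 1.3. *Let $L$ be of the form* (D) *or* (ND). *Let $Q$ be any open set which the diffusion leaves almost surely, for instance any open subset of $\{t>0\}$. There are disjoint open sets $Q_1,\dots,Q_J\subset Q$, with $J=J(n,\nu)$, such that almost every path ends in one of them. Let $\omega_j^X$ be the part of $\omega^X$ carried by the paths ending in $Q_j$.*

(a) *For each nonnegative solution $u$ there are finite Borel functions $f_1,\dots,f_J$ on $\partial Q$ such that $u$ tends to $f_j(Y)$ along almost every path which ends in $Q_j$ and exits at $Y$. The formula*
$$u(X)=\sum_{j=1}^J\int f_j\,d\omega_j^X$$
*is a bijection between bounded solutions and $J$-tuples of bounded Borel functions, with $f_j$ taken modulo $\omega_j$-null sets.*

(b) *Suppose $Q$ is thick. For $\omega_j$-almost every $Y$ there is a nontangential region*
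$$G_j(Y)\subset\{X\in Q:\ d(X)\ge c|X-Y|\},\qquad c=c(n,\nu,c_0)>0,$$
*which contains a cylinder of radius $c2^{-k}$ inside $C_{5\cdot2^{-k}}(Y)$ for a set of integers $k$ of lower density at least $1/3$. These regions do not depend on $u$. For each nonnegative solution $u$ and $\omega_j$-almost every $Y$,*
$$u(X)\to f_j(Y)\qquad\text{as }X\to Y,\ X\in G_j(Y).$$

Here a set is $\omega_j$-null if it is null for every $\omega_j^X$. Some of the $Q_j$ may be empty.

*Remark* 1.1. The half-space $\{t>0\}$, cylinders $\Omega\times(0,\infty)$ over bounded Lipschitz domains (with $r_0<\infty$), and domains above Lip$(1,1/2)$ graphs are thick and satisfy the strong form of (1.4). Thus we recover the doubling estimates of [SY] in these sets. The independence of $\gamma$ from $K$ is part of our definition. We do not characterize the weaker property in which $\gamma$ may depend on $K$.

*Remark* 1.2. Theorem 1.1(b) does not extend to (ND). Let $n=2$, $Q=\{x\ne0\}$, and $a=I+x\otimes x/|x|^2$. The radial part of the diffusion is a Bessel process of dimension $3/2$, whose hitting time of $0$ has a positive continuous density. Hence (P) holds, while $\omega=0$ for the heat equation.

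Thickness cannot be dropped from Theorem 1.2. Remove the intervals $[2i\varepsilon,(2i+1)\varepsilon]\times\{1\}$, $i\in\mathbb Z$, from $\mathbb R\times(0,\infty)$. The heat equation satisfies (P) uniformly in $\varepsilon\in(0,1)$. But a chain from $(0,2)$ through the line $t=1$ has at least $c\log(1/\varepsilon)$ links.

Sufficient conditions for doubling in time-dependent domains have been given for graph domains [Ny], Reifenberg flat domains [HLN], and domains of NTA or chord-arc type [FG], [BHHLN]; see also the discussion in [E, Appendix D]. We know of no earlier necessary and sufficient condition. For the Laplacian, the counterpart of Theorem 1.2 is due to Aikawa and Hirata [AH] and Azzam [Az]. Theorem 1.1(b) is in the spirit of [LSW]. It contrasts with the regularity of boundary points, which in the parabolic case does depend on the operator, by Petrovskii's example (see [JKL]). For the Laplacian, the bounded multiplicity in Theorem 1.3(a) goes back to Bishop [Bi], and the optimal bound two to Tsirelson [T]. A triple point theorem for the heat equation is in [MP].

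In Section 3 we transfer (P) between divergence operators. In Section 4 we show that (P) improves itself to doubling. As in [SY] and in the box method of [BB], this is done by playing a fixed power against an arbitrarily large one. Section 5 contains the proof of Theorem 1.3.

The letters $N$ and $c$ stand for positive constants which depend only on $n$, $\nu$ and the constants in the hypotheses at hand.

## 2. Notation and known results

The parabolic boundary $\partial_pQ$ consists of the points $Y\in\partial Q$ from which one can enter $Q$ along a curve with nondecreasing time. The lower half of $C_r(X)$ is denoted by $C_r^-(X)$.

The *$L$-diffusion* is a continuous strong Markov process $W_\theta=(w_\theta,t-\theta)$, $\theta\ge0$, in $\mathbb R^{n+1}$. It starts at $X=(x,t)$ under $\mathbb P^X$. In case (D), its transition density is the fundamental solution $\Phi$. In case (ND), we fix any strong Markov solution of the martingale problem. Such a solution exists (see [Kr]), and it is unique when $a$ is continuous. Let $\tau$ be the exit time from $Q$, and set
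$$\omega^X(F)=\mathbb P^X(\tau<\infty,\ W_\tau\in F).$$

A *solution* in $Q$ is a locally bounded Borel function with $u(X)=\mathbb E^Xu(W_\sigma)$ whenever $\sigma$ is the exit time from an open set compactly contained in $Q$. This is the usual notion in case (D), and in case (ND) with continuous coefficients. The function $X\mapsto\omega^X(F)$ is a solution.

We use four classical results, in which $N=N(n,\nu)$.

THEOREM 2.1 ([M], [KS], [Kr]). *Solutions are continuous. If $u\ge0$ is a solution in $Q$ and $(X,X')$ is a link, then $u(X')\le Nu(X)$.*

THEOREM 2.2. *For $h,\lambda>0$,*
$$\mathbb P^X\Big(\sup_{\theta\le h^2}|w_\theta-x|\ge\lambda h\Big)\le Ne^{-\lambda^2/N}.$$
*In particular, paths are locally Hölder continuous of every order less than $1/2$.*

THEOREM 2.3. *For $\kappa>0$ there is $p=p(n,\nu,\kappa)>0$ with the following property. If a Borel set $F\subset C_h^-(X)$ satisfies $|F|\ge\kappa|C_h^-(X)|$, then with $\mathbb P^X$-probability at least $p$ the path meets $F$ before leaving $C_h(X)$.*

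THEOREM 2.4 ([A]). *In case* (D), *with $h^2=t-s>0$,*
$$N^{-1}h^{-n}e^{-N|x-y|^2/h^2}\le\Phi(x,t;y,s)\le Nh^{-n}e^{-|x-y|^2/(Nh^2)}.$$

In case (ND), Theorem 2.2 is the exponential martingale inequality and Theorem 2.3 is the Krylov–Safonov estimate [KS]. In case (D), they follow from Theorem 2.4 and its local version [FSt].

## 3. The divergence case

Let $L_1$ and $L_2$ be of the form (D), with matrices $a$ and $b$. A subscript indicates the operator.

3.1. *Comparison of survival probabilities.* Fix a closed set $E\subset\mathbb R^{n+1}$ and two time levels $t_2<t_1$. For a path starting at level $t_1$, let $S(B')$ be the event that it avoids $E$ down to and including level $t_2$, and arrives there in $B'\subset\mathbb R^n$.

LEMMA 3.1. *Let $q=5\nu^{-4}$.*

(a) *For balls $B,B'\subset\mathbb R^n$, the numbers*
$$m_i=(|B||B'|)^{-1/2}\int_B\mathbb P_i^{(x,t_1)}(S(B'))\,dx$$
*satisfy $m_2\ge m_1^q$.*

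(b) *If $E$ is compact, the numbers $k_i=\int_{\mathbb R^n}\big[1-\mathbb P_i^{(x,t_1)}(S(\mathbb R^n))\big]dx$ satisfy $k_2\le qk_1$.*

Part (b) is a form of Lanconelli's equivalence of capacities [La]. The proof follows Nash's argument for the logarithm of a solution [Na], [NS], with the Gaussian weight replaced by the density of the conditioned $L_1$-diffusion. The entropy identity behind (3.2) is familiar for Schrödinger bridges; see [GLR].

*Proof. Step 1.* We first work on a flat torus $\mathbb T$, with smooth $a,b$, a smooth potential $V(x,t)\ge0$, and smooth $f,g:\mathbb T\to(0,1]$. On $[t_2,t_1]$ solve
$$L_iu_i=Vu_i,\quad u_i(t_2)=f;\qquad\quad -v_t=\operatorname{div}(a^T\nabla v)-Vv,\quad v(t_1)=g.$$
These functions take values in $(0,1]$. Put
$$I_i=\int g\,u_i(t_1),\qquad m_i=I_i\Big(\int f\int g\Big)^{-1/2},\qquad \varrho=\frac{u_1v}{I_1},$$
and let $\alpha=\nabla\log u_1$, $\beta=\nabla\log v$, $\zeta=\nabla\log u_2$. Then
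$$\varrho_t=\operatorname{div}\big(\varrho(a\alpha-a^T\beta)\big),\qquad \nabla\varrho=\varrho(\alpha+\beta),$$
so $\varrho(t)$ is a probability density for each $t$. Since $(\log u_2)_t=\operatorname{div}(b\zeta)+b\zeta\cdot\zeta-V$, integration by parts gives

$$\frac d{dt}\int\varrho\log u_2=\int\varrho\,\big[b\zeta\cdot\zeta-(a\alpha-a^T\beta)\cdot\zeta-b\zeta\cdot(\alpha+\beta)-V\big].\tag{3.1}$$

In the special case $b=a$, $u_2=u_1$, the bracket equals $-a\alpha\cdot\alpha-V$. Using $f\le1$ and Jensen's inequality, we get
$$\iint\varrho\,(\nu|\alpha|^2+V)\le\int\varrho(t_1)\log\frac1{u_1(t_1)}\le\log\frac{\int g}{I_1}.$$
Reversing time gives the same estimate with $\beta,f$ in place of $\alpha,g$. Adding the two,

$$\iint\varrho\,\big(\nu|\alpha|^2+\nu|\beta|^2+2V\big)\le2\log(1/m_1).\tag{3.2}$$

In particular, $m_1\le1$.

For general $b$, the bracket in (3.1) is at least
$$\nu|\zeta|^2-2\nu^{-1}(|\alpha|+|\beta|)|\zeta|-V\ \ge\ -2\nu^{-3}(|\alpha|^2+|\beta|^2)-V .$$
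Hence, by (3.2),
$$\int\varrho(t_1)\log u_2(t_1)\ge e_f-4\nu^{-4}\log(1/m_1),\qquad e_f=\frac1{I_1}\int v(t_2)f\log f .$$
Since $u_1\le1$, another application of Jensen's inequality yields
$$\frac{m_2}{m_1}=\int\varrho(t_1)\frac{u_2(t_1)}{u_1(t_1)}\ge\exp\int\varrho(t_1)\log u_2(t_1).$$
Thus $m_2\ge m_1^q\exp e_f$.

*Step 2.* Let $f$ and $g$ tend almost everywhere to the indicators of sets $B',B\subset\mathbb T$ of positive measure. Either $m_1\to0$ or $e_f\to0$, so $m_2\ge m_1^q$ in the limit. Weak solutions converge in $L^2$ under bounded almost everywhere convergence of the coefficients. The inequality therefore holds for measurable $a,b$ and bounded $V\ge0$.

Now let $E$ be closed in $\mathbb T\times\mathbb R$. Let $V_j=j^4$ on the $1/j$-neighborhood of $E$, and $V_j=0$ elsewhere. Along a path which avoids $E$, the integral of $V_j$ vanishes for large $j$. A path which meets $E$ spends time at least $j^{-3}$ in that neighborhood for large $j$, by Hölder continuity, so the integral tends to infinity. The Feynman–Kac formula now gives (a) on the torus.

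Taking $B=B'=\mathbb T$, we obtain
$$1-k_2/|\mathbb T|\ge(1-k_1/|\mathbb T|)^q\ge1-qk_1/|\mathbb T|,$$
which is (b) on the torus.

Finally, restrict the coefficients and $E$ to a large cube, extend them periodically, and let the cube exhaust $\mathbb R^n$. By Theorem 2.2 and dominated convergence, the numbers $m_i$ and $k_i$ on the torus tend to those on $\mathbb R^n$. $\square$

3.2. *Transfer of the power bound.*

LEMMA 3.2. *If $L_1$ satisfies* (P) *or* (P\*) *in $Q$, then $L_2$ satisfies the same condition, with other constants.*

*Proof.* Fix $K$, $Y$, and a pole $X$ admissible for the condition in question. Replacing $r$ by $r/(2K)$, we may assume $r\le\frac12\min(\rho,d(X))$. Put
$$R=\varepsilon r^2/\rho,\qquad \ell=\log(\rho/R).$$
Then $\ell\ge\log(1/\varepsilon)$ and $r^2/R^2\ge e^\ell$. We take $\varepsilon$ small, depending on $K$, so that $\ell$ is as large as needed below and $N_{2K}\le e^\ell$. In this proof $C$ and $N$ depend only on $n,\nu,\gamma$.

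Set
$$t_1=t-r^2/4,\qquad t_2=s+3R^2,\qquad B=B_{r/2}(x),\qquad B'=B_{\lambda R}(y).$$
Here $\lambda=C_1\sqrt\ell$, with $C_1=C_1(n,\nu,\gamma)$ large. For large $\ell$ we have $\lambda R\le r/2$. Every $Z\in B\times\{t_1\}$ is an admissible pole with $2K$ in place of $K$. Hence

$$\omega_1^Z(\triangle_R)\ge p:=e^{-(\gamma+1)\ell}.\tag{3.3}$$

A path from $Z$ which exits in $\triangle_R$ is still in $Q$ at level $t_2$, and it then reaches $B_R(y)$ within time $4R^2$. By Theorem 2.2, the paths lying outside $B'$ at level $t_2$ contribute at most $Ne^{-\lambda^2/N}\le p/2$ to (3.3).

Apply Lemma 3.1(a) with $E=\mathbb R^{n+1}\setminus Q$. Since $|B'|\le|B|$, we have $m_1\ge p/2$. So for some $Z\in B\times\{t_1\}$,

$$\mathbb P_2^Z(S(B'))\ge(|B'|/|B|)^{1/2}(p/2)^q\ge e^{-C\ell}.\tag{3.4}$$

Next let $F=\overline{C_R(Y)}\setminus Q$, and let $\varphi_i(z)$ be the probability that the $L_i$-diffusion from $(z,s+2R^2)$ meets $F$. By (3.3) and Theorem 2.4, $p\le NR^{-n}\int\varphi_1$. Lemma 3.1(b), with the operators interchanged, gives $\int\varphi_2\ge R^np/N$. By Theorem 2.2, the part of this integral outside $B'$ is at most $NR^ne^{-\lambda^2/N}$. Hence $\int_{B'}\varphi_2\ge R^np/N$ as well. The lower bound in Theorem 2.4 now gives, for every $z\in B'$,
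$$\mathbb P_2^{(z,t_2)}(W\text{ meets }F)\ge N^{-1}e^{-N\lambda^2}p\ge e^{-C\ell}.$$

The probability that this path leaves $B_r(y)$ within time $4R^2$ is at most $N\exp(-e^\ell/N)$, which is much smaller. A path which starts in $Q$ at level $t_2$ and meets $F$ without leaving $B_r(y)$ exits $Q$ in $\triangle_r$. Therefore

$$\omega_2^{(z,t_2)}(\triangle_r)\ge e^{-C\ell}\qquad\text{if }z\in B',\ (z,t_2)\in Q.\tag{3.5}$$

The pair $(X,Z)$ is a link. By (3.4), (3.5), the Markov property and Theorem 2.1,
$$\omega_2^X(\triangle_r)\ge e^{-C\ell}=\varepsilon^C(r/\rho)^{2C}.$$
The exponent $2C$ does not depend on $K$. $\square$

## 4. The general case

From now on $L$ is of either form.

4.1. *Auxiliary results.* The first lemma says that a path is unlikely to travel far while remaining close to the boundary.

LEMMA 4.1. *Suppose that* (P) *holds or that $Q$ is thick. For each $\varepsilon>0$ there is $M\ge1$ such that, for all $X\in Q$ and $r\le r_0$, the following event has $\mathbb P^X$-probability at least $1-\varepsilon$:*

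(4.1) *the path stays in $C_r(X)$ for $\theta\le3r^2/M$, and by time $r^2/M$ it has either left $Q$ or met the set $\{d\ge r/M\}$.*

*Proof.* We claim that, for $h\le r_0$,

$$\mathbb P^X\big(\tau>2h^2,\ \ d(W_\theta)<ch\text{ for all }\theta\le2h^2\big)\le1-c.\tag{4.2}$$

If $Q$ is thick, take $c=c_0$. The event is empty if $d(X)\ge c_0h$. Otherwise apply (1.3) at a nearest boundary point.

Now assume (P), and consider the compact convex paraboloids
$$U_l=\{(z,t-\theta):\ 0\le\theta\le l^2,\ |z-x|\le\sqrt\theta\}.$$
Let $l>0$ be the supremum of those $l'\le h$ for which $U_{l'}\subset Q$. Put $X'=(x,t-l^2/2)$. Then $C_{l/2}(X')\subset Q$, so $d\ge l/4$ on $F=\overline{C_{l/4}(X')}$. By Theorem 2.3, the path meets $F$ with probability at least $p(n,\nu)$. If $l=h$, this proves (4.2).

If $l<h$, the bottom of $U_l$ contains a point $Y\notin Q$. The rest of the segment from $Y$ to $X$ lies in $Q$, so $Y\in\partial_pQ$. For $Z\in F$, the time from $Y$ to $Z$ is between $7l^2/16$ and $9l^2/16$, and $|z-y|\le5l/4$. Thus $Z\in\Gamma_3(Y)$. By (P), a path from $Z$ leaves $Q$ above level $t-2l^2$ with probability at least $1/N_3$. This proves (4.2) in the remaining case.

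Take $h=r/(cM)$ with $M\ge1/c$, and iterate (4.2). Together with Theorem 2.2, this shows that (4.1) fails with probability at most $(1-c)^{\lfloor c^2M/2\rfloor}+Ne^{-M/N}$. $\square$

When (P) is assumed, we use Lemma 4.1 with

$$\varepsilon=2^{-\gamma-1}.\tag{4.3}$$

LEMMA 4.2. *Let $Y\in\partial_pQ$. Suppose that* (P) *holds and $X\in\Gamma_K(Y)$, or that* (P\*) *holds and $X\in\Pi_K(Y)$. Then, with $N$ depending also on $K$,*

$$\mathbb P^X(\tau>r^2)\le N(\rho/r)^\gamma\,\omega^X(\triangle_r)\qquad(r\le\rho/2).\tag{4.4}$$

*Proof.* The first case is immediate. In the second, let $h_j=2^{-j}r$, and let $p_j$ be the probability that the path leaves $C_{h_j}(X)$ before $\tau$. The left side of (4.4) is at most $p_0$.

Apply Lemma 4.1, with radius $h_j$, at the exit time from $C_{h_j}(X)$. Suppose (4.1) occurs and the path goes on to leave $C_{h_{j-1}}(X)$ before $\tau$. Then before $\tau$ it meets a point $Z\in C_r(X)$ with $d(Z)\ge h_j/M$. Such a point lies in $\Pi_{2K}(Y)$, so (P\*) gives
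$$\omega^Z(\triangle_r)\ge\omega^Z(\triangle_{h_j/M})\ge N^{-1}(h_j/\rho)^\gamma .$$
By the strong Markov property,
$$p_{j-1}\le\varepsilon p_j+N2^{j\gamma}(\rho/r)^\gamma\,\omega^X(\triangle_r),\qquad j\ge1.$$
Iterating, and using (4.3) and $p_j\le1$, we obtain (4.4). $\square$

The next lemma relates $\omega$ to chains. For elliptic estimates of this type see [An], [AH].

LEMMA 4.3. *Let $Q$ be thick, $X\in Q$, $Y\in\partial Q$, $r>0$, and $p=\omega^X(\triangle_r(Y))$. Then, with $N=N(n,\nu,c_0)$,*

$$p\ge c_0N^{-k(X,Y,c_0r)},\qquad k(X,Y,2r)\le N\Big(1+\log\frac1p+\log_+\frac{d(X)}r\Big).\tag{4.5}$$

*Proof.* The first inequality follows from (1.3) and Theorem 2.1. For the second, we convert paths into chains and estimate the number of links.

*Step 1.* Let $Y_0\in\partial Q$ and $h>0$. By (1.3) and Theorem 2.2, a path starting in $Q\cap\overline{C_h(Y_0)}$ leaves $Q$ before leaving $C_{Nh}(Y_0)$ with probability at least $c_0/2$. Iterating around a boundary point nearest to $Z\in Q$, we find $\alpha>0$ such that

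$$\mathbb P^Z\big(W\text{ leaves }C_{\lambda d(Z)}(Z)\text{ by time }\tau\big)\le N\lambda^{-2\alpha}\qquad(\lambda\ge1).\tag{4.6}$$

*Step 2.* Start at $Z\in Q$, and put $d=d(Z)$ and $h=\delta d/4$. A *move* runs until the path leaves the cylinder of radius $h$ centered at its starting point. A *block* consists of consecutive moves, up to the first endpoint $Z'$ with $d(Z')\le\delta d$ or $|Z'-Z|\ge\Lambda d$. Throughout the block, the distance to the complement of $Q$ is at least $3h$. By (4.6), we can fix $\delta$ small and $\Lambda$ large so that

$$\mathbb E^Z(d(Z')/d)^\alpha\le\delta^\alpha+N(\Lambda+2)^\alpha\Lambda^{-2\alpha}\le1/4.\tag{4.7}$$

Suppose the $i$th move lasts for time $\vartheta_ih^2$, where $0<\vartheta_i\le1$. Divide its chord into $l_i=\lceil1/\vartheta_i\rceil$ equal parts. Each part has displacement at most $h/l_i\le h\sqrt{\vartheta_i/l_i}$, so it is a link.

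Conditionally on the past, Theorem 2.2 gives $\mathbb P(l_i>m)\le Ne^{-m/N}$ and $\mathbb E\vartheta_i\ge c$. Choose $N_1$ so that $\mathbb E(l_i-N_1\vartheta_i)\le-1$. By Taylor's formula, $\mathbb E\exp\beta(l_i-N_1\vartheta_i)\le1$ for all small $\beta>0$.

Over one block, $\sum\vartheta_i\le(4\Lambda/\delta)^2+1$. By optional stopping, the number $l=\sum l_i$ of links in the block satisfies $\mathbb E^Ze^{\beta l}\le4$ for some $\beta=\beta(n,\nu,c_0)>0$. With (4.7) and the Cauchy–Schwarz inequality, this yields

$$\mathbb E^Z\big[e^{\beta l/2}(d(Z')/d)^{\alpha/2}\big]\le1.\tag{4.8}$$

*Step 3.* We may assume $p>0$ and $X\notin C_{2r}(Y)$. Run consecutive blocks from $X$. Let $X_m$ be the endpoint of the $m$th block, and $\ell_m$ the total number of links up to that point. By continuity of paths, $X_m\to W_\tau$ when $\tau<\infty$. By (4.8),
$$H_m=e^{\beta\ell_m/2}\big(d(X_m)/d(X)\big)^{\alpha/2}$$
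is a supermartingale. Hence $\sup_mH_m>3/p$ with probability at most $p/3$.

Let $\eta=cp^{1/(2\alpha)}$ with $c$ small. By (4.6), the probability that the path meets $\{d\le\eta r\}\setminus C_{2r}(Y)$ and later exits in $\triangle_r$ is also at most $p/3$.

So some path exits in $\triangle_r$ and belongs to neither of these two events. Its first block endpoint $X_m$ in $C_{2r}(Y)$ satisfies $d(X_m)\ge\frac34\delta\eta r$ and $H_m\le3/p$. These inequalities give the bound in (4.5) for $\ell_m$. $\square$

4.2. *Proof of Theorem* 1.1. The doubling property clearly implies (P). Conversely, let $X$ and $Y$ be as in either case of Lemma 4.2, and put $u(Z)=\omega^Z(\triangle_r)$. If $X\in\Gamma_K(Y)$ and $R>\rho/2$, then (1.1) follows from (P) and $\omega^X\le1$. So let $r<R\le\rho/2$.

Put $R_j=2^jR$, and let $j^*$ be the largest $j$ with $R_j\le\rho/2$. For $0\le j\le j^*$, let $T_j$ be the hitting time of $\overline{C_{R_j}(Y)}$, and set
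$$b_j=\mathbb P^X\big(T_j<\tau,\ T_j<t-s+R^2\big).$$
Then $\omega^X(\triangle_R)\le b_0\le b_1\le\dots\le b_{j^*}$. Since $T_{j^*}\ge3\rho^2/4>r^2$, Lemma 4.2 gives

$$b_{j^*}\le N(R_{j^*}/r)^\gamma u(X).\tag{4.9}$$

Let $j<j^*$ satisfy $4^j\ge M$. Apply Lemma 4.1, with radius $R_j$, at time $T_{j+1}$. Consider a path counted in $b_j$ for which (4.1) occurs. Since $|W_{T_{j+1}}-Y|=2R_j$, we have $T_j\ge T_{j+1}+3R_j^2/M$. The path therefore meets $\{d\ge R_j/M\}$ at least $2R_j^2/M$ units of time before $T_j$.

At time $T_j$ it is above level $s-R^2$, and $R^2\le R_j^2/M$. So before $\tau$ it meets
$$F_j=\{Z=(z,t'):\ |Z-Y|\le3R_j,\ \ t'-s\ge R_j^2/M,\ \ d(Z)\ge R_j/M\}.$$
We have $F_j\subset\Gamma_{3M}(Y)$, so (P) gives $u\ge N_{3M}^{-1}(r/3R_j)^\gamma$ on $F_j$. By the strong Markov property,
$$b_j\le\varepsilon b_{j+1}+N(R_j/r)^\gamma u(X).$$

In view of (4.3), the numbers $\tilde b_j=(r/R_j)^\gamma b_j$ satisfy $\tilde b_j\le\frac12\tilde b_{j+1}+Nu(X)$. Starting from (4.9), we conclude that $\tilde b_j\le Nu(X)$ for $j=\min(j^*,\lceil\log_4M\rceil)$. Since $R_j\le NR$ for this $j$,
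$$\omega^X(\triangle_R)\le b_j\le N(R/r)^\gamma\omega^X(\triangle_r).$$
This is (1.1), and (1.2) is contained in (P). Part (a) is proved. Part (b) follows from (a) and Lemma 3.2. $\square$

4.3. *Proof of Theorem* 1.2. If $X\in\Gamma_K(Y)$, then (1.3) gives $\omega^X(\triangle_{2K\rho/c_0})\ge c_0$. Hence (1.1) implies (1.2).

By the first inequality in (4.5), condition (1.4) implies the power bound with $\gamma=A\log N$. By the second inequality and $d(X)\le K\rho$, the power bound implies (1.4) with $A=N(\gamma+1)$. Both implications hold separately for each pair $X,Y$. Thus (P) is equivalent to semi-uniformity, and (P\*) to the strong form of (1.4). It remains to apply Theorem 1.1(a). $\square$

## 5. The Fatou theorem

5.1. *Auxiliary results.* As in [Bi], the point is that a set in which paths end must occupy a definite fraction of space near their endpoints.

Put $\delta_k=2^{-k}$ and $\varepsilon_0=2^{-3(n+4)}$, and let $V_k\subset Q$, $k\ge1$, be open sets. Call $Z\in Q$ *$k$-narrow* if a path from $Z$ stays in $V_k$, up to and including its exit from $C_{\delta_k}(Z)$, with probability at most $\varepsilon_0$.

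For a path with exit point $Y=W_\tau$, call $k$ *exceptional* if both of the following hold:

- every point of $Q\cap C_{4\delta_k}(Y)$ is $k$-narrow;
- every $W_\theta\in C_{4\delta_k}(Y)$ with $\theta<\tau$ lies in $V_k$.

LEMMA 5.1. *Almost surely, the exceptional $k$ have upper density at most $1/3$.*

*Proof.* Fix the starting point $X$ and an integer $k_0$. It suffices to consider paths with $4\delta_{k_0}\le|Y-X|\le k_0$. For $m>k_0$, cover this region by at most $N(k_0)2^{m(n+2)}$ cylinders $C_{\delta_m}(Y')$ centered in it. Fix one of them, and fix a set $\mathcal K\subset\{k_0,\dots,m\}$ with at least $m/3$ elements.

Suppose that $Y\in C_{\delta_m}(Y')$ and that all $k\in\mathcal K$ are exceptional. For each $k\in\mathcal K$, the path first hits $\overline{C_{2\delta_k}(Y')}$ at a $k$-narrow point $Z$. It then leaves $C_{\delta_k}(Z)$ while staying in $V_k$. These pieces of the path begin at stopping times and do not overlap. The event thus has probability at most $\varepsilon_0^{m/3}$.

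Summing over $Y'$ and $\mathcal K$ gives $N(k_0)2^{-m}$, and the Borel–Cantelli lemma applies. $\square$

For an open set $V\subset Q$, put
$$D(V,Y)=\liminf_{m\to\infty}\frac1m\sum_{k=1}^m\frac{|V\cap C_{5\delta_k}(Y)|}{|C_{5\delta_k}(Y)|}.$$

COROLLARY 5.2. *There is $c_1=c_1(n,\nu)>0$ such that $D(V,W_\tau)\ge c_1$ for almost every path which ends in $V$.*

*Proof.* Take $V_k=V$. We first show that $Z$ is $k$-narrow whenever $|V\cap C_{\delta_k}(Z)|\le\kappa\delta_k^{n+2}$, for a suitable $\kappa=\kappa(n,\nu)$. This is Landis's narrow domain argument.

Consider $m$ consecutive exits from cylinders of radius $\delta_k/(2m)$. All these cylinders lie in $C_{\delta_k}(Z)$. If $\kappa$ is small, depending on $m$, then $V$ fills at most half of the lower half of each. By Theorem 2.3, the path stays in $V$ with probability at most $(1-p)^m$. This is at most $\varepsilon_0$ for large $m$.

For a path ending in $V$, the second condition in the definition of exceptional $k$ holds for all large $k$. By Lemma 5.1, $Q\cap C_{4\delta_k}(Y)$ contains a point which is not $k$-narrow for a set of $k$ of lower density at least $2/3$. For these $k$, $|V\cap C_{5\delta_k}(Y)|\ge\kappa\delta_k^{n+2}$. $\square$

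5.2. *Proof of Theorem* 1.3(a). Stop all paths at $\tau$. Let $\mathcal I$ be the $\sigma$-field of events which are unaffected by deleting an initial piece of duration less than $\tau$. The exit point is $\mathcal I$-measurable.

If $u$ is a nonnegative or bounded solution, martingale convergence gives a finite $\mathcal I$-measurable limit $u^*=\lim_{\theta\uparrow\tau}u(W_\theta)$. For bounded $u$ we have $u(X)=\mathbb E^Xu^*$. Conversely, if $\varphi$ is bounded and $\mathcal I$-measurable, then $h_\varphi(X)=\mathbb E^X\varphi$ is a solution. Lévy's theorem, applied at the exit times from an exhaustion of $Q$, gives $h_\varphi^*=\varphi$ almost surely.

In particular, for $A\in\mathcal I$, almost every path in $A$ ends in the open set
$$V_A=\{X\in Q:\ \mathbb P^X(A)>1/2\}.$$
Disjoint events give disjoint sets.

Let $\mathbb P=\sum_{i\ge1}2^{-i}\mathbb P^{X_i}$, where $\{X_i\}$ is dense in $Q$. By continuity of solutions, a $\mathbb P$-null event in $\mathcal I$ is null for every $\mathbb P^X$. Since $L^1(\mathbb P)$ is separable, $\mathcal I$ is generated modulo null sets by one real random variable $\xi$. Let $\pi_Y$ be the conditional law of $\xi$ given $W_\tau=Y$, and put $J=\lfloor1/c_1\rfloor$.

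We claim that for almost every $Y$ the support of $\pi_Y$ has at most $J$ points. Otherwise there are disjoint intervals $I_0,\dots,I_J$ with rational endpoints, and a set of $Y$ of positive measure, such that $\pi_Y(I_i)>0$ for all $i$. The sets $V^i=V_{\{\xi\in I_i\}}$ are disjoint. By Corollary 5.2, $D(V^i,Y)\ge c_1$ for almost every $Y$ with $\pi_Y(I_i)>0$. Hence for some $Y$,
$$1<(J+1)c_1\le\sum_{i=0}^JD(V^i,Y)\le1,$$
a contradiction.

List the atoms of $\pi_Y$ in increasing order as Borel functions $\xi_1(Y),\dots,\xi_J(Y)$, giving the missing ones the value $+\infty$. The events $A_j=\{\xi=\xi_j(W_\tau)\}$ belong to $\mathcal I$ and partition the path space up to a null set. Put $Q_j=V_{A_j}$. Almost surely, a path ends in $Q_j$ exactly when it belongs to $A_j$.

On $A_j$, the variable $\xi$ is a function of $W_\tau$. Thus every $\mathcal I$-measurable variable has the form
$$\sum_{j=1}^Jf_j(W_\tau)1_{A_j},$$
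with $f_j$ unique modulo $\omega_j$-null sets. Together with the correspondence between $u$ and $u^*$, this proves (a). $\square$

5.3. *Proof of Theorem* 1.3(b). Let $\mathbb P_{Y,j}$ be the conditional law of the path under $\mathbb P$, given $A_j$ and $W_\tau=Y$. An event of full $\mathbb P$-measure has full $\mathbb P_{Y,j}$-measure for $\omega_j$-almost every $Y$.

Take $M$ from Lemma 4.1 with $\varepsilon=\varepsilon_0$, and let $V_k=\{Z\in Q:d(Z)<\delta_k/M\}$. For large $k$, every point of $Q$ is $k$-narrow. By Lemma 5.1, the path almost surely meets
$$E_k(Y)=\{Z\in C_{4\delta_k}(Y):\ d(Z)\ge\delta_k/M\}$$
for a set of $k$ of lower density at least $2/3$. By Fatou's lemma, for $\omega_j$-almost every $Y$, the integers $k$ with
$$\mathbb P_{Y,j}(W\text{ meets }E_k(Y))\ge1/2$$
have lower density at least $1/3$.

For each such $k$, put $h=\delta_k/(4M)$. Cover $E_k(Y)$ by at most $N_2=N_2(n,M)$ cylinders of radius $h/4$ centered in it. One of them, say $U_k$, is met with $\mathbb P_{Y,j}$-probability at least $1/(2N_2)$. Let $U_k'$ be its translate by $-h^2$ in time. Then $(Z,X)$ is a link for all $Z\in U_k$ and $X\in U_k'$. Also, $U_k'\subset C_{5\delta_k}(Y)$, and $d(X)\ge|X-Y|/(10M)$ on $U_k'$. We define
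$$G_j(Y)=\bigcup_kU_k'.$$

It remains to prove convergence. As in [BD], we use the Harnack inequality to pass from paths to regions. Let $u\ge0$ be a solution. For rational $\lambda\ge0$, the function
$$v_\lambda(X)=u(X)+\lambda-2\,\mathbb E^X\min(u^*,\lambda)$$
is a solution with $v_\lambda^*=|u^*-\lambda|$. Since $\mathbb E^Xu^*\le u(X)$, we have $v_\lambda\ge|u-\lambda|$. By Theorem 2.1, $|u(X)-\lambda|\le Nv_\lambda(W_\theta)$ whenever $(W_\theta,X)$ is a link. Letting first $\theta\uparrow\tau$ and then $\lambda\to u^*$, we obtain, almost surely,

$$\lim_{\theta\uparrow\tau}\ \sup\big\{|u(X)-u^*|:\ (W_\theta,X)\text{ is a link}\big\}=0.\tag{5.1}$$

For $\omega_j$-almost every $Y$, (5.1) holds $\mathbb P_{Y,j}$-almost surely with $u^*=f_j(Y)$. Fix such a $Y$, and let $X_i\in U_{k_i}'$ tend to $Y$. With $\mathbb P_{Y,j}$-probability at least $1/(2N_2)$, the path meets $U_{k_i}$ for infinitely many $i$, at times tending to $\tau$. By (5.1), $u(X_i)\to f_j(Y)$ along a subsequence. The same argument applies to every subsequence of $\{X_i\}$, so $u(X_i)\to f_j(Y)$. $\square$
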